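# Noether's gonality theorem for very general complete intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^{n+r}$ be a very general complete intersection of dimension $n$ and large multidegree $(d_1,\dots,d_r)$. We prove that its covering gonality and its degree of irrationality are equal to $d_1\cdots d_r$ minus constants that depend only on $n$ and $r$. In codimension two both invariants equal $d_1d_2-2n-2$. For surfaces with $r\ge2$ both equal $d_1\cdots d_r-3r$. These results follow from a description of all maps of low degree from subvarieties of $X$ to projective spaces. We also prove the formula conjectured by Bastianelli, Ciliberto, Flamini and Supino for the covering gonality of hypersurfaces of degree $d\ge 2n+2$.

## 1. Introduction

The *degree of irrationality* $\operatorname{irr}(X)$ of a complex $n$-fold is the least degree of a dominant rational map $X\dashrightarrow\mathbb P^n$. The *covering gonality* $\operatorname{cov.gon}(X)$ is the least gonality of a curve through a general point of $X$. One has $\operatorname{cov.gon}(X)\le\operatorname{irr}(X)$.

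Throughout, $X\subset\mathbb P^N$ is a very general complete intersection of type $d_1\le\dots\le d_r$. Its dimension is $n=N-r\ge1$ and its degree is $D=d_1\cdots d_r$.

### Previous results

Noether's theorem says that a smooth plane curve of degree $d\ge2$ has gonality $d-1$. For very general hypersurfaces of degree $d\ge2n+1$, Bastianelli, De Poi, Ein, Lazarsfeld and Ullery [BDELU] proved that $\operatorname{irr}(X)=d-1$. For $d\ge 2n+2$, Bastianelli, Ciliberto, Flamini and Supino [BCFS] proved
$$d-\Big\lfloor\tfrac{\sqrt{16n+9}-1}{2}\Big\rfloor\le\operatorname{cov.gon}(X)\le d-\Big\lfloor\tfrac{\sqrt{16n+1}-1}{2}\Big\rfloor, \tag{1}$$
and conjectured that the upper bound is always attained.

For complete intersection curves, Lazarsfeld [La] proved $\operatorname{gon}(X)\ge(d_1-1)d_2\cdots d_r$. Hotchkiss, Lau and Ullery [HLU] showed, under mild conditions on the degrees, that the gonality is computed by a linear projection.

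For $n,r\ge2$, Problem 4.1 of [BDELU] asked for lower bounds that are multiplicative in the degrees. Stapleton and Ullery [SU] treated type $(2,d)$ and some cases of type $(3,d)$. After work of Chen [Ch] and Levinson–Stapleton–Ullery [LSU], the problem was solved by Chen, Church and Zhao [CCZ]. For general $X$ with all $d_j\ge n$ they proved
$$\operatorname{cov.gon}(X)\ge\big(d_1-2(n+1)\sqrt{d_1}\big)(d_2-n+1)\cdots(d_r-n+1)+1 .$$
This determines both invariants up to a factor $1-o(1)$, but with an unbounded additive error. To my knowledge, no exact value was known when $n,r\geq 2$ and all the degrees are large. See [CM] for a survey.

### New results

**Theorem A.** *Given $n$ and $r$, there is $d_0$ such that the following holds whenever $d_1\ge d_0$.*

1. *Every irreducible curve in $X$ has gonality at least $D-N^{2r+2}$.*
2. *There are integers $\gamma(n,r)$ and $\iota(n,r)$, independent of the multidegree, such that*
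$$\operatorname{cov.gon}(X)=D-\gamma(n,r),\qquad \operatorname{irr}(X)=D-\iota(n,r).$$
3. *If $r=2$, or if $n\le2\le r$, then*
$$\operatorname{cov.gon}(X)=\operatorname{irr}(X)=D-r(n+1).$$
4. *If $r=3$, then $\operatorname{irr}(X)=D-3(n+1)$.*

*In cases 3 and 4, every map $X\dashrightarrow\mathbb P^n$ of minimal degree is a projection from an $(r-1)$-plane, followed by a Cremona transformation.*

The connecting gonality and the $k$-irrationality degrees of [BCFS, §5] lie between $\operatorname{cov.gon}$ and $\operatorname{irr}$, so part 3 determines them too. The restrictions on $n$ and $r$ are necessary. The formula $\iota=r(n+1)$ fails for each $n\ge3$ when $r\gg0$, and for each $r\ge4$ when $n\gg0$ (§5.4).

Theorem A rests on the following structure theorem. It applies to all subvarieties of $X$, whether or not they move.

**Theorem B.** *Given $N$ and $M$, there are $c$ and $d_0$ such that the following holds whenever $d_1\ge d_0$. Let $Y\subseteq X$ be an irreducible subvariety of dimension $s\ge1$, and let $\varphi:Y\dashrightarrow\mathbb P^s$ be dominant of degree at most $MD$. Then there are an effective zero-cycle $R$ on $X$ with $\deg R\le c$, and a family of $r$-dimensional, possibly reducible, subvarieties $V_y\subset\mathbb P^N$ meeting $X$ properly, such that*
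$$V_y\cdot X=\varphi^{-1}(y)+R\qquad\text{for general }y\in\mathbb P^s .$$
*In particular $kD-c\le\deg\varphi\le kD$, where $k=\deg V_y$.*

So up to $MD$, every integer that is not just below or equal to a multiple of $D$ is a gap in the sense of [BCFS, §5.4]. The same method describes the subvarieties of low degree.

**Theorem C.** *Given $N$ and $M$, there is $d_0$ such that the following holds whenever $d_1\ge d_0$. Every irreducible $Y\subseteq X$ of dimension $s\ge1$ and degree at most $MD$ is the proper intersection $V\cdot X$ with a subvariety $V\subseteq\mathbb P^N$ of dimension $s+r$. In particular $D$ divides $\deg Y$.*

This is the statement predicted by Griffiths and Harris [GH] for curves on threefold hypersurfaces, here in a bounded range of degrees and in any codimension. For hypersurfaces, results of this kind are due to Wu [Wu] and Chen–Yang [CY]. For $r\geq 2$, [CCZ] proved $\deg Y\ge D$.

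**Theorem D.** *For every $n\ge1$, a very general hypersurface $X\subset\mathbb P^{n+1}$ of degree $d\ge2n+2$ has*
$$\operatorname{cov.gon}(X)=d-\Big\lfloor\tfrac{\sqrt{16n+1}-1}{2}\Big\rfloor .$$

This is Conjecture 1.3 of [BCFS], except for the two degrees $d=2n$ and $d=2n+1$, which we do not treat. The thresholds $d_0$ above are effective but large. Unlike [CCZ], we need $X$ to be very general.

### Method

We regard the generic fibre $Z$ of $\varphi$ as one closed point over $\mathbb C(\mathbb P^s)$, and study the degrees of the equations needed to cut it out. These *partial degrees* come from work of Chardin–Philippon [CP] and Walsh [Wa].

The key step, in §3, is to differentiate with respect to the coefficients of $X$. This shows that the last $r$ partial degrees are at least constant multiples of $d_1,\dots,d_r$. The other partial degrees are then bounded, so $Z$ lies on an $r$-fold $V$ of bounded degree. Liaison shows that $Z$ is almost all of $V\cap X$. As in [BDELU], the residual points cannot move, because they would trace curves of small gonality.

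### Conventions

Let $S$ be the space of $r$-tuples of forms of degrees $d_1,\dots,d_r$. We assume that $X$ is defined by a *generic* $F=(F_1,\dots,F_r)\in S$, meaning that its coefficients are algebraically independent over $\mathbb Q$. Any two generic tuples are conjugate under $\operatorname{Aut}(\mathbb C)$. We write $f_j$ for $F_j$ in an affine chart defined over $\mathbb Q$.

Transcendence degrees are over $\mathbb Q$ unless another base is given. We use the following observation over any extension of $\mathbb C$.

$(\ast)$ *If $F$ lies in a closed subset of $S$ defined over a field of transcendence degree $\tau$, then that subset has codimension at most $\tau$.*

A point $x\in X(\mathbb C)$ is *generic* if $\operatorname{trdeg}\mathbb Q(F,x)=\dim S+n$. By spreading out, $\operatorname{cov.gon}(X)$ is the least gonality of a curve through a generic point.

## 2. Hilbert functions and partial degrees

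Let $K$ be a field of characteristic zero. For $V\subset\mathbb P^N_K$, let $I_V(t)$ be the space of forms of degree $t$ vanishing on $V$, and let $h_V(t)$ be its codimension.

**Lemma 2.1.** *If $V$ is reduced of pure dimension $k$, then $t\,h_V(t)\ge(t+k)\,h_V(t-1)$ for all $t\ge1$.*

*Proof.* We may assume that $K$ is algebraically closed. Choose coordinates so that $(x_0:\dots:x_k):V\to\mathbb P^k$ is finite, and étale over $o=(1:0:\dots:0)$. Let $q_1,\dots,q_e$ be the points over $o$. The functions $y_i=x_i/x_0$, $1\le i\le k$, are local coordinates at each $q_a$.

For a form $G$ of degree $t$, the Taylor expansions of $G/x_0^t$ give an element of $K[[y]]^e$. Order the monomial vectors of $K[[y]]^e$ by degree, then lexicographically, then by position. The *initial term* of an element is its smallest term.

Suppose that $G$ is nonzero on a component $V'$ of degree $e'$. The norm of $G|_{V'}$ is a nonzero form of degree $te'$ on $\mathbb P^k$. Its expansion at $o$ is the product of $e'$ of the expansions of $G$, so one of these has order at most $t$. Hence the initial term of $G$ has degree at most $t$.

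Homogenize with $x_0$. The initial terms in position $a$ then form a set $E_{a,t}$ of monomials of degree $t$ in $x_0,\dots,x_k$. We have $h_V(t)=\sum_a|E_{a,t}|$ and $x_iE_{a,t-1}\subset E_{a,t}$ for $0\le i\le k$. Therefore
$$(t+k)|E_{a,t-1}|=\sum_{x^\alpha\in E_{a,t-1}}\sum_{i=0}^k(\alpha_i+1)\le\sum_{x^\beta\in E_{a,t}}\sum_{i=0}^k\beta_i=t\,|E_{a,t}|.$$
Sum over $a$. ∎

Let $Z\subset\mathbb P^N_K$ be integral over $K$, of dimension $s$ and codimension $q$. For $1\le i\le q$, the *partial degree* $\delta_i$ is the least $t\ge1$ such that every component through $Z$ of the zero set of $I_Z(t)$ has codimension at least $i$. Thus $\delta_1\le\dots\le\delta_q$. If $s>0$, put $\delta_N=\infty$.

The next lemma is a variant of results in [CP, Wa], valid over nonclosed fields.

**Lemma 2.2.**

(a) *$\deg Z\ge\delta_1\cdots\delta_q/N!$.*

(b) *$h_Z(t)/(t+1)$ is nondecreasing for $0\le t<\delta_N$.*

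(c) *If $s=0$, then $h_Z(t)=\deg Z$ for $t\ge N(\delta_N-1)$.*

*Proof.* Put $w(t)=N-\#\{i:\delta_i\le t\}$. The zero set of $I_Z(t)$ has a component $W\supset Z$ of dimension $w(t)$. The Hilbert functions of $W$ and $Z$ agree up to degree $t$. By Lemma 2.1,
$$t\,h_Z(t)\ge(t+w(t))\,h_Z(t-1).$$
This gives (b), since $w(t)\geq1$ for $t<\delta_N$. For $T\ge\delta_q$ it gives
$$h_Z(T)\ge\prod_{t=1}^T\frac{t+w(t)}t=\binom{T+s}s\prod_{i=1}^q\prod_{t=1}^{\delta_i-1}\frac{t+N-i+1}{t+N-i}=\binom{T+s}s\prod_{i=1}^q\frac{\delta_i+N-i}{N-i+1}.$$
Letting $T\to\infty$ proves (a).

For (c), choose $G_1,\dots,G_N\in I_Z(\delta_N)$ such that $Z$ is isolated in their zero set. Work over $\overline K$, in an affine chart containing $Z$. Write
$$G_j(x)-G_j(y)=\sum_k g_{jk}(x,y)(x_k-y_k),\qquad\deg g_{jk}\le\delta_N-1,$$
and put $\Delta=\det(g_{jk})$.

Fix a geometric point $p$ of $Z$, and let $A=\mathcal O_p/(G_1(y),\dots,G_N(y))$. For any other point $p'$ of $Z$, Cramer's rule gives $\Delta(p',y)=0$ in $A$. On the other hand, $\Delta(p,y)$ is the transition determinant from the parameters $y_k-p_k$ to the regular sequence $G_j(y)$. It therefore generates the socle of $A$ [BH, §2.3], and is nonzero.

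Apply to $\Delta\in\overline K[x]\otimes A$ a linear functional on $A$ that is nonzero on the socle. The result is a polynomial of degree at most $N(\delta_N-1)$ that vanishes at every point of $Z$ except $p$. ∎

## 3. The main inequality

In §§3–5 we assume $d_1\ge2N$, and $K$ is any field containing $\mathbb C$. Put
$$\kappa=d_1+\dots+d_r-2N,\qquad\theta=N!\,(4N^2)^r .$$
A closed point $Z\in X_K$ is called *dependent* if $h_Z(\kappa)<\deg Z$.

**Lemma 3.1.** *Let $Z\subset X_K$ be integral of dimension $s$. Let $p\in K(Z)^N$ be the affine coordinates of its generic point. Let $K_0\subset K$ be a finitely generated field, and let $1\le j\le r$. If $\operatorname{trdeg}(K_0(p)/K_0)\le s+r-j$, then*
$$h_Z(d_j)\le\operatorname{trdeg}K_0 .$$

*Proof.* Consider the $K(Z)$-subspaces of $K(Z)^N$
$$T=\{\partial p:\partial\in\operatorname{Der}_{K_0}K(Z)\},\qquad T'=\{\partial p:\partial\in\operatorname{Der}_KK(Z)\}.$$
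We have $T'\subset T$, $\dim T'=s$ and $\dim T\le s+r-j$. The $r-j+1$ differentials $df_j(p),\dots,df_r(p)$ vanish on $T'$, so they are linearly dependent on $T$. Choose $b_j,\dots,b_r\in K(Z)$, not all zero, such that $\sum_{l\ge j}b_l\,df_l(p)$ vanishes on $T$.

Let $\partial\in\operatorname{Der}_{K_0}K$, and extend it to $K(Z)$. Write $f^\partial$ for the result of applying $\partial$ to the coefficients of $f$. Differentiating $f_l(p)=0$ gives $f_l^\partial(p)+df_l(p)(\partial p)=0$. Hence $f^\partial$ lies in the kernel of the $K$-linear map
$$\Psi:S_K\to K(Z),\qquad g\mapsto\sum_{l\ge j}b_l\,g_l(p).$$
The tuples $f^\partial$ form a $K$-subspace of dimension $\operatorname{trdeg}(K_0(F)/K_0)$, which is at least $\dim S-\operatorname{trdeg}K_0$. Thus $\operatorname{rank}\Psi\le\operatorname{trdeg}K_0$. If $b_l\ne0$, then $\operatorname{rank}\Psi\ge h_Z(d_l)\ge h_Z(d_j)$. ∎

**Theorem 3.2.** *Let $Z\subset X_K$ be integral of dimension $s$. Suppose that $s>0$, or that $Z$ is a dependent closed point. Then $Z$ lies on an integral $V\subset\mathbb P^N_K$ of dimension $s+r$ with*
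$$\deg V\le\theta\cdot\frac{\deg Z}D .$$

*Proof.* Write $h=h_Z$. Choose a monomial basis for the forms of degree $t$ modulo $I_Z(t)$. Then $I_Z(t)$ is spanned by forms of the shape "a monomial minus a combination of basis monomials". Each of these has at most $h(t)$ coefficients other than $0$ and $1$. Call such forms *sparse*.

We construct integral schemes $\mathbb P^N_K=V_0\supset V_1\supset\dots\supset V_{N-s}=Z$, with $V_i$ of codimension $i$. Given $V_{i-1}$, the definition of $\delta_i$ provides a sparse $G_i\in I_Z(\delta_i)$ that does not vanish on $V_{i-1}$. Let $V_i$ be a component of $V_{i-1}\cap\{G_i=0\}$ containing $Z$. By Bézout's theorem, $\deg V_i\le\delta_1\cdots\delta_i$.

Let $K_i$ be the field generated by the coefficients of $G_1,\dots,G_i$. By sparseness, $\operatorname{trdeg}K_i\le N\,h(\delta_i)$. Each geometric component of $V_i$ is a component of the intersection of $\{G_i=0\}$ with a geometric component of $V_{i-1}$. By induction it is defined over $\overline{K_i}$. So the generic point $p$ of $Z$ satisfies $\operatorname{trdeg}(K_i(p)/K_i)\le N-i$. Lemma 3.1 with $i=n-s+j$ gives
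$$h(d_j)\le N\,h(\delta_{n-s+j})\qquad(1\le j\le r). \tag{2}$$

Next, $\delta_N\ge d_r/(2N)$. This is trivial if $s>0$. If $Z$ is dependent, Lemma 2.2(c) gives $N(\delta_N-1)>\kappa$, so $N\delta_N>d_r-N\ge d_r/2$.

Fix $j$. Put $\delta=\delta_{n-s+j}$ and $t=\min(d_j,\delta_N-1)$, so that $t+1\ge d_j/(2N)$. If $\delta\le t$, then (2) and Lemma 2.2(b) give
$$N\,h(\delta)\ge h(t)\ge h(\delta)\,\frac{t+1}{\delta+1}.$$
Thus $\delta+1\ge(t+1)/N$. This inequality also holds if $\delta>t$. In both cases $\delta_{n-s+j}\ge d_j/(4N^2)$. By Lemma 2.2(a),
$$\deg V_{n-s}\le\delta_1\cdots\delta_{n-s}\le\frac{N!\,\deg Z}{\prod_{j=1}^r\delta_{n-s+j}}\le\theta\,\frac{\deg Z}D .$$
Take $V=V_{n-s}$. ∎

The next lemma follows from Ein's variational argument [E]. We include the proof.

**Lemma 3.3.** *Let $Y\subseteq X$ be irreducible of dimension $s\ge1$, and let $\varphi:Y\dashrightarrow\mathbb P^s$ be dominant. Then the generic fibre of $\varphi$ is a dependent closed point of $X_{\mathbb C(\mathbb P^s)}$.*

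*Proof.* We must show that general fibres fail to impose independent conditions on forms of degree $\kappa$. Restricting to the preimage of a general line, we may assume that $Y$ is a curve. Let $u:C\to Y$ be its normalization, and let $H$ be the hyperplane class on $C$. By Riemann–Roch, a fibre of $C\to\mathbb P^1$ fails to impose independent conditions on $|K_C|$. So it suffices to show that $K_C-\kappa H$ is effective.

Let $\mathcal N$ and $\mathcal N'$ be the normal sheaves of $u$ in $\mathbb P^N$ and in $X$. There is a locally split exact sequence
$$0\to\mathcal N'\to\mathcal N\xrightarrow{dF}\textstyle\bigoplus_j\mathcal O_C(d_j)\to0 .$$
Choose derivations $\partial_g$ of $\mathbb C$, linear in $g\in S$, with $F^{\partial_g}=-g$. Extend $\partial_g$ locally to $\mathcal O_C$ and apply it to the coordinates of $u$. Two extensions differ by a vector field on $C$. We therefore get a global section $\sigma(g)$ of $\mathcal N$ with $dF(\sigma(g))=g$.

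In particular, $\sigma$ maps $\mathcal M=\ker(S\otimes\mathcal O_C\to\bigoplus\mathcal O_C(d_j))$ to $\mathcal N'$. The bundle $\mathcal M(1)$ is globally generated by the Koszul relations.

Any vector in the fibre of $\mathcal N'$ at $y\in C$ is the value of a linear vector field $\xi$ with $(\xi F)(u(y))=0$. Write
$$\xi=\big(\xi-\sigma(\xi F)\big)+\sigma(\xi F).$$
The first summand is a global section of $\mathcal N'$. The value of the second at $y$ comes from the fibre of $\mathcal M$. Hence $\mathcal N'(1)$ is globally generated, and its determinant $K_C-(\sum d_j-N-n)H$ is effective. Since $n<N$, we are done. ∎

Applying Theorem 3.2 to the generic fibre of a pencil, and using $\deg V\ge1$, we obtain a first bound.

**Corollary 3.4.** *Every irreducible curve in $X$ has gonality at least $D/\theta$.*

## 4. Proofs of Theorems B and C

**Lemma 4.1.** *Let $\Omega\supset\mathbb C$ be algebraically closed. Let $K_0\subset\Omega$ have transcendence degree at most $\tau$, and suppose $d_1\ge\tau+r$.*

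(a) *A closed subset of $\mathbb P^N_\Omega$ of dimension at most $r-1$, defined over $K_0$, meets $X_\Omega$ in at most $\tau$ points.*

(b) *Let $W$ be an $r$-dimensional complete intersection of degree $e$, defined over $K_0$. Then $W\cap X_\Omega$ is finite, and its length at each point is at most $e(\tau+r)^r$.*

*Proof.* (a) Any $\tau+1$ distinct points of the subset are defined over a field of transcendence degree at most $\tau+(r-1)(\tau+1)=r(\tau+1)-1$. They impose $r(\tau+1)$ independent conditions on $S$. By $(\ast)$ they cannot all lie on $X$.

(b) Put $t=\tau+r$. Fix $p\in W(\Omega)$ and an affine chart containing $p$. Let
$$\Sigma=\{g\in S_\Omega:\ \operatorname{length}\mathcal O_{W,p}/(g_1,\dots,g_r)>et^r\},$$
where infinite length is allowed. This is a closed cone, defined over a field of transcendence degree at most $t$. By $(\ast)$, it suffices to show that $\operatorname{codim}\Sigma>t$.

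Let $S'\subset S_\Omega$ be the subspace of tuples of polynomials of degree at most $t$. If $g\in\Sigma\cap S'$, then by Bézout's theorem $p$ is not an isolated zero of $g$ on $W$. So, in the affine chart, some $g_j$ vanishes on a positive-dimensional component of $W\cap\{g_1=\dots=g_{j-1}=0\}$. Given $g_1,\dots,g_{j-1}$, there are finitely many such components, and each imposes at least $t+1$ linear conditions on $g_j$. Thus $\Sigma\cap S'$ has codimension at least $t+1$ in $S'$.

Every component of $\Sigma$ contains $0$, and so meets $S'$. Hence $\operatorname{codim}\Sigma\ge t+1$. ∎

**Proposition 4.2.** *Given $N$ and a positive integer $b$, there are $c$ and $d_0$ such that the following holds whenever $d_1\ge d_0$. Let $Z\in X_K$ be a dependent closed point, and let $V\supset Z$ be integral of dimension $r$ and degree at most $b$. Then $V$ meets $X_K$ properly, and*
$$V\cdot X_K=Z+R,$$
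*where $R$ is effective, disjoint from $Z$, and of degree at most $c$.*

*Proof.* Put
$$a=nb+N-1,\qquad\tau=(n+1)\binom{a+N}N,\qquad c=\tau\,b^n(\tau+r)^r,$$
and take $d_0>c$.

Forms of degree $b$ cut out $V$ as a set, and cut it out as a scheme at its generic point (use cones over $V$). By Bertini's theorem, $n$ general members of $I_V(b)$ define a reduced complete intersection $W$ of dimension $r$, of which $V$ is a component. By Lemma 4.1(b), $\Gamma=W\cap X_K$ is a finite complete intersection.

We use the Cayley–Bacharach theorem [EGH, Theorem CB7]. Let $\Gamma'$ and $\Gamma''$ be residual subschemes of a finite complete intersection $\Gamma\subset\mathbb P^N$ of type $(e_1,\dots,e_N)$, and let $a,\kappa\geq0$ satisfy $a+\kappa=\sum e_i-N-1$. The theorem states that
$$\dim I_{\Gamma'}(a)/I_\Gamma(a)=\deg\Gamma''-h_{\Gamma''}(\kappa).$$
Our $a$ and $\kappa$ satisfy this numerical condition. Taking $\Gamma''=Z$, we obtain a form $A$ of degree $a$ such that
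$$A\notin I_\Gamma(a),\qquad A\cdot\mathcal I_Z\subset\mathcal I_\Gamma(a).$$
The second property says that, away from $\{A=0\}$, the scheme $\Gamma$ is contained in $Z$. By the first, and because $W$ is reduced, there is a component $V'$ of $W$ on which $A$ is nonzero.

The cycle $V'\cdot X_K$ is effective, has degree at least $D>c$, and is a subcycle of $[\Gamma]$. The set $V'\cap\{A=0\}$ has dimension $r-1$. Geometrically, it is defined over the algebraic closure of the field generated by the coefficients of $A$ and of the equations of $W$. That field has transcendence degree at most $\tau$. By both parts of Lemma 4.1, the part of $V'\cdot X_K$ supported on $\{A=0\}$ has degree at most $c$.

The remaining part is therefore nonzero, so it equals $Z$. In particular $A$ is nonzero at $Z$, and $\Gamma$ is reduced there. Hence $W$ is smooth at $Z$, which forces $V'=V$. ∎

**Lemma 4.3.** *If $K=\mathbb C(\mathbb P^m)$, then every closed point of $X_K$ of degree less than $D/\theta$ comes from a point of $X(\mathbb C)$.*

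*Proof.* Such a point gives a variety $T$, a dominant map $T\dashrightarrow\mathbb P^m$ of degree less than $D/\theta$, and a map $T\dashrightarrow X$. If the last map is nonconstant, it is nonconstant on the preimage of a general line. The gonality of a curve is at most that of any curve dominating it. We would get a curve in $X$ of gonality less than $D/\theta$, contrary to Corollary 3.4. ∎

**Proof of Theorem B.** Take $b=\lceil\theta M\rceil$ in Proposition 4.2, and enlarge $d_0$ so that $D>\theta c$. Let $K=\mathbb C(\mathbb P^s)$, and let $Z$ be the generic fibre of $\varphi$. It is dependent by Lemma 3.3. By Theorem 3.2 it lies on an integral $r$-fold $V$ of degree at most $b$. Proposition 4.2 gives $V\cdot X_K=Z+R$, and $R$ is defined over $\mathbb C$ by Lemma 4.3. Now spread out over an open subset of $\mathbb P^s$. ∎

**Proof of Theorem C.** Use the same constants. By Theorem 3.2 over $\mathbb C$, the variety $Y$ lies on an irreducible $V$ of dimension $s+r$ and degree at most $b$.

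Let $\Pi$ be cut out by $s$ linear forms with indeterminate coefficients, and let $K$ be generated over $\mathbb C$ by these coefficients. The schemes $Z=Y_K\cap\Pi$ and $V_K\cap\Pi$ are integral, because they are generic fibres of integral incidence varieties. The point $Z$ is dependent, by Lemma 3.3 applied to linear projections of $Y$.

Proposition 4.2 gives $(V_K\cap\Pi)\cdot X_K=Z+R$. By Lemma 4.3, $R$ is supported on points of $X(\mathbb C)$. But $\Pi$ contains no such point, so $R=0$. Therefore $V$ meets $X$ properly and $\deg Y=D\deg V$. This gives $V\cdot X=Y$. ∎

## 5. Proof of Theorem A

In this section $d_1$ is large in terms of $N$. By Lemma 4.1(b), every $r$-plane meets $X$ in a finite scheme, of length $D$.

Let $\varphi$ be as in Theorem B, with $\deg\varphi\le D$. Since $D>c$, each $V_y$ is an $r$-plane $L_y$. So
$$L_y\cdot X=\varphi^{-1}(y)+R,\qquad R=\sum_{i=1}^k m_ip_i,\qquad m:=\deg R=D-\deg\varphi. \tag{3}$$
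The planes $L_y$ move and the points $p_i$ do not. Hence the $p_i$ lie on an $(r-1)$-plane.

The Grassmannians of $(r-1)$-planes and of $r$-planes have dimensions $r(n+1)$ and $(r+1)n$. Lemma 4.1 gives $k\le r(n+1)$ and $m_i\le(rn+n+r)^r$. Thus $m\le N^{2r+2}$, which proves part 1.

### 5.1. The upper bound in parts 3 and 4

**Lemma 5.1.** *If $r\ge2$, some $(r-1)$-plane meets $X$ in at least $r(n+1)$ points. Consequently $\operatorname{irr}(X)\le D-r(n+1)$.*

*Proof.* Put $\ell=r(n+1)$. Consider tuples $(\Lambda,q_1,\dots,q_\ell,G)$, where $\Lambda$ is an $(r-1)$-plane, the $q_i\in\Lambda$ are distinct, and $G\in S$ vanishes at every $q_i$. They form a smooth variety of dimension $\dim S$. It suffices to find a point where its projection to $S$ has injective differential.

Fix $\Lambda=\mathbb P(U)$. The cotangent space of the Grassmannian at $\Lambda$ is $U\otimes U^\perp$. Choose a basis $\hat q_i\otimes\omega_i$ of general decomposable tensors. Since $r\geq2$, the corresponding points $q_i\in\Lambda$ are distinct. Choose $G$ vanishing at the $q_i$ such that $G_1,\dots,G_{r-1}$ restrict to local coordinates on $\Lambda$ at each $q_i$, and $dG_r(q_i)=\omega_i$.

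Take a tangent vector along which $G$ is constant. The equations $G_r(q_i)=0$ show that the velocity of $\Lambda$ is killed by every $\hat q_i\otimes\omega_i$, so it is zero. The other equations then show that the velocity of each $q_i$ is zero. This proves the first claim.

Projection from such a plane has finite fibres on $X\smallsetminus\Lambda$. It is therefore dominant, of degree at most $D-\ell$. ∎

### 5.2. The lower bound in parts 3 and 4

Let $\varphi$ be either a minimal pencil on a curve $Y$ through a generic point that computes $\operatorname{cov.gon}(X)$, or a map on $Y=X$ that computes $\operatorname{irr}(X)$. In both cases (3) applies.

Choose $x\in Y$ generic over a finitely generated field of definition of $F$, $Y$, $\varphi$ and the data in (3). Then $x$ is a generic point of $X$, since it specializes to one. Put $L=L_{\varphi(x)}$. Let $\xi$ be the part of the scheme $L\cap X$ supported at the $p_i$. It has length $m$, and $x\notin\xi$.

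**Lemma 5.2.** *Suppose $r\ge2$ and $\xi$ has embedding dimension at most $2$ at each point. Then $m\le r(n+1)$. If equality holds, the $p_i$ span an $(r-1)$-plane.*

*Proof.* Choose a hyperplane $\Lambda\subset L$ containing the $p_i$. We bound the transcendence degree of a field of definition of $(\Lambda,L,\xi,x)$.

- The flag $\Lambda\subset L$ contributes at most $r(n+1)+n$.
- The point $x\in L$ contributes at most $r$.
- Each $p_i\in\Lambda$ contributes at most $r-1$.
- Given $p_i$, the part of $\xi$ at $p_i$ contributes at most $(r-1)(m_i-1)$.

For the last item, take affine coordinates on $L$ centred at $p_i$. Two of them embed this scheme in the plane. Punctual subschemes of the plane of length $m_i$ depend on $m_i-1$ parameters [Br]. Each of the other $r-2$ coordinates is an element of the maximal ideal, which has dimension $m_i-1$.

The total is at most $r(n+1)+n+r+(r-1)m$. The scheme $\xi\cup\{x\}$ imposes $r(m+1)$ independent conditions on $S$, because $d_1\ge m$. Therefore
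$$\dim S+n\ \le\ \operatorname{trdeg}\mathbb Q(F,x,\Lambda,L,\xi)\ \le\ \dim S+n+r(n+1)-m .$$
This gives $m\le r(n+1)$. If the $p_i$ do not span a hyperplane of $L$, we can choose $\Lambda$ transcendental over all the other data. The left side then increases by one, and $m<r(n+1)$. ∎

Since $\xi\subset L\cap X$, its embedding dimension is at most $\min(n,r)$. So Lemmas 5.1 and 5.2 prove part 3.

Now let $r=3$ and $Y=X$. Embedding dimension $3$ at $p_i$ would mean that $L$ lies in the projective tangent space of $X$ at $p_i$. This is impossible, because $x\in L$ was chosen generically on $X$ after $p_i$ was fixed. So Lemma 5.2 applies again and proves part 4.

In both cases, for a minimal map $\varphi:X\dashrightarrow\mathbb P^n$, the $p_i$ span a fixed $(r-1)$-plane $\Lambda$ contained in every $L_y$. By (3), $\varphi$ and the projection from $\Lambda$ have the same general fibres. They therefore differ by a Cremona transformation.

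### 5.3. Independence of the multidegree

Put $c=N^{2r+2}$. Let $d'$ be a second large multidegree, with space of equations $S'$ and product $D'$. In particular we assume $d_1,d_1'\ge(c+1)^2$. Then elements of $S$ and $S'$ have arbitrary jets modulo $\mathfrak m^{c+1}$ at any $c+1$ distinct points.

**Lemma 5.3.** *Let $p_0,\dots,p_k\in X(\mathbb C)$ be distinct, with $k\le c$ and $p_0$ generic. Fix an affine chart containing them. There is a generic $f'\in S'$ such that $f'\equiv f \pmod{\mathfrak m_{p_i}^c}$ for all $i$, and $p_0$ is a generic point of the complete intersection $X'$ defined by $f'$.*

*Proof.* Let $J$ send a tuple $q=(q_0,\dots,q_k)$ of distinct points and a tuple $g$ of polynomials to $q$ together with the jets of $g$ modulo the $\mathfrak m_{q_i}^c$. Let $B$ be the Zariski closure over $\overline{\mathbb Q}$ of the point $\beta=J(p,f)$. Then
$$I=\{(q,g):g\in S',\ J(q,g)\in B\}$$
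is an affine bundle over $B$. We claim that $I$ dominates $\mathcal X'=\{(q_0,g):g\in S',\ g(q_0)=0\}$.

Choose $g\in S'$ congruent to $f$ modulo each $\mathfrak m_{p_i}^{c+1}$. Then $(p,g)$ is a smooth point of $I$. Let $(\dot p_0,\dot g)$ be tangent to $\mathcal X'$ at $(p_0,g)$. Choose $\dot f\in S$ congruent to $\dot g$ modulo each $\mathfrak m_{p_i}^c$.

The vector $(\dot p_0,\dot f)$ is tangent to the universal complete intersection of multidegree $d$ at its generic point $(p_0,f)$. So there is a derivation $\partial$ of $\mathbb C$ with $\partial p_0=\dot p_0$ and $f^\partial=\dot f$. By the chain rule,
$$dJ_{(p,g)}(\partial p,\dot g)=dJ_{(p,f)}(\partial p,\dot f)=\partial\beta\in T_\beta B .$$
Thus $(\partial p,\dot g)$ is tangent to $I$, which proves the claim.

Now take $f'$ generic over $\overline{\mathbb Q}(\beta)$ in the fibre of $I$ over $\beta$. Then $(p,f')$ is a generic point of $I$, so $(p_0,f')$ is a generic point of $\mathcal X'$. ∎

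Take $\varphi$ and $p_0=x$ as in §5.2, take $p_1,\dots,p_k$ as in (3), and choose $X'$ by Lemma 5.3. Resolve $y\mapsto L_y$ to a morphism on a smooth projective rational variety $T$. Let $\mathcal L\to T$ be the resulting $\mathbb P^r$-bundle, with evaluation map $\mu:\mathcal L\to\mathbb P^N$.

The schemes $\mu^{-1}X$ and $\mu^{-1}X'$ are finite and flat over $T$, of degrees $D$ and $D'$. Whether the length at $p_i$ is at least $m_i$ depends only on the equations modulo $\mathfrak m_{p_i}^{m_i}$. Hence $\mu^{-1}X'$ contains $T\times\{p_i\}$ with multiplicity at least $m_i$. Every other component of $\mu^{-1}X'$ has degree at most $D'-m$ over $T$.

*Covering gonality.* Here $T=\mathbb P^1$. Take a component of $\mu^{-1}X'$ through $(\varphi(p_0),p_0)$. It is not contracted by $\mu$, because the general $L_y$ does not contain $p_0$. Its image is a curve of gonality at most $D'-m$ through a generic point of $X'$. So $\operatorname{cov.gon}(X')\le D'-m$.

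*Degree of irrationality.* Here $\dim T=n$. By (3), $\mu_*[\mu^{-1}X]=[X]$, so $\mu$ has degree one. Therefore $\mu_*[\mu^{-1}X']=[X']$, and some component of $\mu^{-1}X'$ is birational to $X'$. So $\operatorname{irr}(X')\le D'-m$.

Exchanging the two multidegrees proves part 2. This completes the proof of Theorem A. ∎

### 5.4. The restrictions on $n$ and $r$ are necessary

Let $p\in X$, and let $\Lambda\ni p$ be an $(r-1)$-plane. If every $r$-plane $L\supset\Lambda$ meets $X$ with length at least $m$ at $p$, then projection from $\Lambda$ gives $\iota(n,r)\ge m$.

*Fixed $n\ge3$ and $r\to\infty$.* If $\binom{t+n-1}n\le r$, we can choose $\Lambda$ to contain $\operatorname{Spec}\mathcal O_{X,p}/\mathfrak m^t$. Then $L\cap X$ is cut out in $X$ by $n$ functions of order at least $t$, so its length is at least $t^n$. Thus $\iota(n,r)\ge(n!-o(1))\,r$, and $n!>n+1$.

*Fixed $r\ge4$ and $n\to\infty$.* By [DM, Théorème 2.1], forms of degrees $a_1,\dots,a_l$ on $\mathbb P^{N-1}$ vanish on a common $k$-plane provided that
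$$(k+1)(N-1-k)\ge\sum_i\binom{a_i+k}k\qquad\text{and}\qquad N-1\ge2k+l.$$
Apply this with $k=r-2$ to the Taylor terms of degrees $1,\dots,t-1$ of the $f_j$ at $p$. We get a plane $\Lambda$ on which all the $f_j$ have order at least $t$, where
$$t^{r-1}\sim\frac{(r-1)\,(r-1)!}r\,n .$$
Write $\Lambda=\{y=0\}$ in $L$. The substitution $y=u^t$ multiplies the length by $t$, and makes all $r$ equations have order at least $t$. So the length of $L\cap X$ at $p$ is at least $t^{r-1}$. Since $(r-1)\,(r-1)!>r^2$ for $r\ge4$, this exceeds $r(n+1)$ for large $n$.

## 6. Hypersurfaces: proof of Theorem D

Fix $m\ge4$. Put
$$E=\bigoplus_{j=1}^{m-1}H^0(\mathbb P^n,\mathcal O(j)),\qquad\mathcal U=\{(f,v)\in E\times\mathbb P^n:f(v)=0\},\qquad\sigma=\binom m2 .$$
Call a rational curve in $\mathcal U$ *vertical* if it lies in a fibre over $E$. The next proof uses the associated-line method of Voisin [V] and Clemens [Cl], which was developed for complete intersections in [BP].

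**Proposition 6.1.** *Suppose $n\ge2$ and $\sigma\ge n+2$. Every irreducible $\mathcal Y\subseteq\mathcal U$ covered by vertical rational curves has codimension greater than $\sigma-n$.*

*Proof.* Enlarging $\mathcal Y$, we may assume that it is invariant under $\mathrm{GL}_{n+1}$, under rescaling each $f_j$, and under adding multiples of $f_i$ to $f_j$ for $i<j$. Let $\nu$ be its codimension, and suppose $\nu\le\sigma-n$.

Let $(f,v)\in\mathcal Y$ be general. Let $E_v\subset E$ consist of the tuples vanishing at $v$, and let $\mathcal Y_v\subset E_v$ be the fibre of $\mathcal Y$ over $v$. Put $T=T_f\mathcal Y_v$ and $Q=E_v/T$. By invariance, $Q$ is the normal space of $\mathcal Y$ in $\mathcal U$.

*Step 1: the associated line.* Let $u:\mathbb P^1\to\mathcal Y$ be a general member of a covering family of vertical curves, passing through $(f,v)$. Let $e>0$ be its degree in $\mathbb P^n$. Let $\mathcal T\subset u^*T_{\mathcal U}$ be the subbundle that agrees generically with $u^*T_{\mathcal Y}$, and let $\mathcal Q$ be the quotient.

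The bundle $\mathcal T$ is generically generated by global sections and receives a nonzero map from $T_{\mathbb P^1}$. So $\deg\mathcal T\ge2$. Since $\deg u^*T_{\mathcal U}=(n+1-\sigma)e$, we get
$$\deg\mathcal Q\le-(\sigma-n-1)e-2. \tag{4}$$

Let $\mathcal M_1=\Omega_{\mathbb P^n}(1)$, whose fibre at a point is the space of linear forms vanishing there. Multiplication by a tuple $P$ of forms of degrees $0,\dots,m-2$ gives a map $\mu_P:u^*\mathcal M_1\to\mathcal Q$. At $(f,v)$ the images of these maps span $Q$.

Suppose that $a$ of the maps already span $Q$. The bundle $(u^*\mathcal M_1)^{\oplus a}$ has degree $-ae$ and embeds in a trivial bundle. All its quotients therefore have degree at least $-ae$. Hence $\deg\mathcal Q\ge-ae$, and (4) gives $a\ge\sigma-n$.

Some $\nu$ of the maps always span $Q$, so $\nu=\sigma-n\ge2$. Moreover every $\mu_P$ has rank at most one at $(f,v)$, since otherwise $\nu-1$ maps would suffice.

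A linear space of maps of rank at most one has either a common image line or a common kernel hyperplane. As $\nu\ge2$, the second case holds. So there is a line $\lambda\ni v$ such that
$$I_\lambda:=\{g\in E:g|_\lambda=0\}\subset T .$$
This line is unique, because $I_\lambda+I_{\lambda'}=E_v$ for distinct lines through $v$.

*Step 2: $\lambda$ is constant in the directions of $I_\lambda$.* Use affine coordinates $z$ centred at $v$. Near $f$, write $\lambda=\{tw:t\in\mathbb C\}$, where $w=(1,w_2,\dots,w_n)$ is a function on $\mathcal Y_v$. The map $\rho_w(g)=g(tw)$ identifies $E_v/I_\lambda$ with $\mathbb C^\sigma$. In particular, $Q$ is a quotient of $\mathbb C^\sigma$.

For $g\in I_\lambda$, let $A_g:\mathbb C^{n-1}\to Q$ be the derivative of $w\mapsto\rho_w(g)$, followed by the quotient map. If $g=\sum_{i\ge2}(z_i-w_iz_1)P_i$, this derivative is $\dot w\mapsto\sum\dot w_i\,tP_i(tw)$. So $g\mapsto A_g$ maps $I_\lambda$ onto $\operatorname{Hom}(\mathbb C^{n-1},Q)$.

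Let $g,g'$ be local vector fields on $\mathcal Y_v$ with values in $I_\lambda$. Differentiate $\rho_w(g')=0$ along $g$, differentiate $\rho_w(g)=0$ along $g'$, and subtract. Since $[g,g']\in T$, we obtain
$$A_g(dw(g'))=A_{g'}(dw(g)).$$
Suppose that $A_g$ has rank at most one and $dw(g)\ne0$. As $g'$ varies, the right side takes every value in $Q$, while the left side stays in a line. This contradicts $\nu\ge2$. The elements $g$ with $\operatorname{rank}A_g\le1$ span $I_\lambda$, so $dw$ vanishes on $I_\lambda$.

*Step 3: identifying $\mathcal Y$.* The rational map $(f,v)\mapsto(v,\lambda)$ from $\mathcal Y$ to the point-line flag variety is equivariant, hence dominant. Its fibre has codimension $\nu+n-1=\sigma-1$ in $E_v$. By Step 2, the tangent space of this fibre contains $I_\lambda$. So the image of the fibre in $E_v/I_\lambda=\mathbb C^\sigma$ is a curve.

It follows that $f|_\lambda\ne0$, and that its orbit under the stabilizer of the flag has dimension at most one. This has three consequences.

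- Rescaling shows that only one $f_j|_\lambda$ is nonzero.
- Adding multiples of $f_j$ to later equations shows that $j=m-1$.
- The automorphisms of $\lambda$ fixing $v$ show that $f_{m-1}|_\lambda$ vanishes only at $v$.

Let $\mathcal Y'$ be the variety of triples $(f,v,\lambda)$ such that $f_j|_\lambda=0$ for $j<m-1$, and $f_{m-1}|_\lambda$ vanishes to order at least $m-1$ at $v$. It is a vector bundle over the flag variety, of dimension
$$\dim E+2n-\sigma-m+1=\dim\mathcal Y.$$
Hence the associated line identifies $\mathcal Y$ birationally with $\mathcal Y'$. The vertical rational curves lift to complete rational curves covering the smooth variety $\mathcal Y'$. The general one has negative canonical degree.

Let $H$ and $H'$ be the hyperplane and Plücker classes. The flag variety has canonical class $-2H-nH'$. The bundle of forms of degree $j$ on $\lambda$ has determinant $\binom{j+1}2H'$. Its line subbundle of forms vanishing to order $j$ at $v$ has class $j(H'-H)$. By adjunction,
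$$K_{\mathcal Y'}=(m-3)H+\Big(\sum_{j=1}^{m-2}\binom{j+1}2+\binom{m-1}2-n\Big)H' .$$
The coefficient of $H'$ is at least $\sigma-n>0$. So $K_{\mathcal Y'}$ has nonnegative degree on every complete curve, a contradiction. ∎

**Proof of Theorem D.** The case $n=1$ is Noether's theorem. Let $n\ge2$, put $m=d-\operatorname{cov.gon}(X)$, and suppose that the formula fails. By (1), $m(m+1)=4n+2$. Then $m\ge5$ and $\sigma-n=n+1-m\ge3$.

We use [BCFS, Proposition 2.12], which applies when $d\ge2n+2$ and $m\ge3$. It says that a general member of a covering family of $(d-m)$-gonal curves has a point $x$ from which it projects onto a rational curve of lines, all having contact at least $m$ with $X$ at $x$.

Take such a member through a generic point $q\ne x$, and let $v\in\mathbb P^n$ be the direction of the line $\overline{xq}$. Let $f\in E$ consist of the Taylor terms of $F$ at $x$ of degrees $1,\dots,m-1$. Then $(f,v)$ lies on a vertical rational curve in $\mathcal U$.

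The triples (equation, point, direction) with contact at least $m$ form a variety of dimension $\dim S+2n+1-m$. Over an affine chart of $\mathbb P^{n+1}$, Taylor expansion identifies it with the product of $\mathcal U$ and an affine space.

Since $X$ contains no line, $q$ is algebraic over $\mathbb Q(F,x,v)$. So this field has transcendence degree at least $\dim S+n$. The closure of $(f,v)$ over $\overline{\mathbb Q}$ therefore has codimension at most $n+1-m=\sigma-n$ in $\mathcal U$.

Spread out the vertical rational curve over $\overline{\mathbb Q}$. The resulting family sweeps out a subvariety of $\mathcal U$ containing that closure. This contradicts Proposition 6.1. ∎
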